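\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Kp}{\overline{K}_{\mathfrak p}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Rist}{\operatorname{Rist}}
\newcommand{\dlog}{\operatorname{dlog}}

\title{\sffamily\bfseries The size of arboreal images: optimal double exponential lower bounds for PCF maps at every base point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
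Let $f$ be a post-critically finite (PCF) rational map of degree $d\geq2$ over a number field $K$, and write $D_N(f,\alpha)$ for the degree of $K(f^{-N}(\alpha))$ over $K(\alpha)$. For polynomials, Pagano deduced from GRH that $D_N(f,\alpha)$ grows at least exponentially.

We show unconditionally that, unless $f$ is a power, Chebyshev or Latt\`es map,
$$\log D_N(f,\alpha)\asymp d^N$$
for \emph{every} algebraic $\alpha$ with infinite backward orbit. The constant in the lower bound is inverse polynomial in the height and the degree of $\alpha$. In particular the dimension minimality conjecture of Leung and Petsche holds for PCF maps. The reason is that, along almost every backward orbit of $\alpha$, the arboreal Galois group eventually contains a fixed open subgroup of the geometric iterated monodromy group.
\end{abstract}

\section{Introduction}
Let $K$ be a number field and let $f\in K(z)$ have degree $d\geq2$. The iterated preimages of a point $\alpha\in\PP(\Kb)$ form a rooted tree, on which the absolute Galois group of $K(\alpha)$ acts. The image $G_\infty(f,\alpha)$ of this action is the \emph{arboreal Galois group}; see \cite{Jones} and \cite[Section 5]{BIJMST} for surveys. Its size is measured by
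$$D_N(f,\alpha):=[K(f^{-N}(\alpha)):K(\alpha)].$$
Counting tree automorphisms gives $\log D_N(f,\alpha)\leq d^N\log(d!)/(d-1)$. One expects $d^N$ to be the true order of magnitude, apart from the special maps and exceptional points defined next.

\begin{definition}
Let $\cP$ be the set of points $f^n(c)$ with $c$ critical and $n\geq1$. The map $f$ is \emph{PCF} if $\cP$ is finite. It is \emph{special} if it is conjugate over $\Kb$ to $z^{\pm d}$, to a Chebyshev polynomial up to sign, or to a Latt\`es map. A point is \emph{exceptional} if its backward orbit is finite.
\end{definition}

Leung and Petsche \cite[Conjecture 2]{LP} conjecture that, for non-exceptional $\alpha$, the estimate $\log D_N(f,\alpha)=o(d^N)$ forces $f$ to be special.

The lower bounds available for arbitrary base points are much weaker. Pagano \cite{Pagano} proved $D_N(f,\alpha)\geq\exp(cN)$ for PCF polynomials under GRH, and for post-critically infinite unicritical polynomials unconditionally. A theorem of Baker \cite[Theorem 1.14]{Baker} gives a little more. It says that a number field of degree $D$ contains $O(D\log D)$ points of canonical height at most $c/D$, and applied to $f^{-N}(\alpha)$ it yields
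\begin{equation}\label{baker}
D_N(f,\alpha)\gg d^N/N
\end{equation}
for every $f$ and every non-exceptional $\alpha$. No argument that also applies to special maps can go beyond exponential growth. In the PCF case, double exponential growth has been established for particular maps at suitably general base points: see \cite{BFHJY} for $-2z^3+3z^2$, \cite{Basilica} for $z^2-1$, and \cite{BGJT} combined with \cite{Pink} for quadratic polynomials outside a thin set. For a general non-special PCF map and a general non-exceptional point, even the fact that $G_\infty(f,\alpha)$ is non-abelian was proved only this year \cite{FP,JSX}.

Our main theorem gives the correct order of $\log D_N(f,\alpha)$ for all PCF maps, uniformly in the base point. Let $h$ be the logarithmic Weil height and put
$$\|\alpha\|:=[K(\alpha):K]\cdot(2+h(\alpha)).$$

\begin{theorem}\label{main}
Let $f$ be a non-special PCF rational map of degree $d\geq2$ over a number field $K$. There is a constant $C=C(f,K)$ such that
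$$D_N(f,\alpha)\geq 2^{\lfloor d^N/\|\alpha\|^{C}\rfloor}$$
for every non-exceptional $\alpha\in\PP(\Kb)$ and every $N\geq0$.
\end{theorem}

Periodic and post-critical base points are allowed, and no orbit is left out.

\begin{corollary}\label{dichotomy}
Let $f$ be PCF and $\alpha$ non-exceptional. As $N\to\infty$, we have $\log D_N(f,\alpha)\asymp N$ if $f$ is special, and $\log D_N(f,\alpha)\asymp d^N$ otherwise.
\end{corollary}

Thus the Leung--Petsche conjecture holds for PCF maps, in the stronger form that $G_\infty(f,\alpha)$ has positive Hausdorff dimension whenever $f$ is not special.

Theorem \ref{main} comes from a Hilbert irreducibility theorem inside a single backward orbit. Let $A$ and $G$ be the Galois groups of the preimage tree of a transcendental $t$ over $K(t)$ and $\Kb(t)$ respectively: the arithmetic and geometric iterated monodromy groups. For $\beta\notin\cP$, specialization embeds $G_\infty(f,\beta)$ in $A$, up to conjugation by $G$.

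\begin{theorem}\label{full}
Let $f$ be as in Theorem \ref{main}. There are an open normal subgroup $G^0$ of $G$ and constants $C,\eta>0$ with the following property. For $\alpha\in\PP(\Kb)\setminus\cP$, the proportion of points $\beta\in f^{-n}(\alpha)$ with
$$G_\infty(f,\beta)\supseteq G^0$$
is at least $\eta$ as soon as $d^n\geq\|\alpha\|^C$, and it tends to $1$ as $n\to\infty$.
\end{theorem}

One has $G^0=G$ unless $f$ is the quotient of a rational map by a non-trivial finite group of M\"obius transformations. We do not compute the constants, and we make no claim about the convergence of $d^{-N}\log D_N(f,\alpha)$. We also do not prove the Leung--Petsche conjecture for post-critically infinite maps, for which the place used below need not exist.

\subsection{Outline of the proofs}
Call $\beta$ \emph{$k$-full} if its arboreal group contains $G$ on the first $k$ levels of the tree. After reducing to $G^0=G$, we show that for one fixed $k$, the $k$-fullness of all vertices of a subtree implies $G_\infty(f,\beta)\supseteq G$ for all sufficiently deep vertices $\beta$ of it (Proposition \ref{criterion}). The group theory behind this is the only place where $f$ has to be non-special. The reduction is close to work of Adams \cite{Adams} and Radi \cite{Radi}, from whom we borrow the word ``mixing''. The commutator arguments are modelled on those for branch groups \cite{Grig} and subdirect products \cite{BHMS}, and Frattini subgroups were used for specialization in \cite{BGJT}.

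To produce $k$-full points we use a finite place $\mathfrak p$ at which the Lyapunov exponent is negative; the product formula supplies one (Proposition \ref{place}). We compare the different of $K_{\mathfrak p}(\beta)$ with the annihilator of the K\"ahler differential $\dd\beta$. Along a random backward orbit, with positive probability, the annihilator becomes deep while the gap between the two stays bounded (Propositions \ref{start} and \ref{walk}). This puts into the local Galois group a non-trivial subgroup that depends only on the position of $\beta$ in Berkovich space. Equidistribution then puts a positive proportion of its conjugates into the global Galois group (Proposition \ref{hit}). Equidistribution is also played against local Galois theory in \cite{FP}, for abelian extensions.

\section{Proof of Theorem \ref{full}: the monodromy group}\label{groups}
In this section $f$ is PCF and not special, and $e_f(z)$ is its local degree at $z$. Recall from \cite[\S\S3--4]{Milnor} that a map is special if and only if it is a finite quotient of an affine map of $\mathbb G_m$ or of an elliptic curve. It is also equivalent that $r(f(z))=e_f(z)r(z)$ for some function $r$ that is infinite at the exceptional points, a positive integer elsewhere, and $1$ off a finite set.

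Let $X=\{1,\dots,d\}$, let $X^*$ be the tree of words and $X^\omega$ its boundary. Write $\xi_n$ for the initial segment of length $n$ of $\xi\in X^\omega$. The \emph{section} $g|_v$ of a tree automorphism is defined by $g(vw)=g(v)\,g|_v(w)$. We write $v*g$ for the automorphism that acts as $g$ below $v$ and trivially elsewhere. All subgroups are taken closed. For a subgroup $H$, let $H[n]$ be the kernel of its action on $X^n$, and put
$$H_v:=\{h|_v: h\in\St_H(v)\},\qquad\text{so that }(H_v)_w=H_{vw}.$$

Choose $\Kb$-automorphisms $\iota_x$, $x\in X$, of $\overline{K(t)}$ sending $t$ to the $d$ roots of $f(z)=t$. Label the tree by $t_{x_1\cdots x_n}:=\iota_{x_1}\cdots\iota_{x_n}(t)$. If $\sigma t_x=t_y$, the section of $\sigma$ at $x$ is induced by $\iota_y^{-1}\sigma\iota_x$. Hence
\begin{equation}\label{selfsim}
G_v=G,\qquad a|_v\in aG\quad(a\in A),\qquad (H\cap G)_v=H_v\cap G\quad(H\leq A).
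\end{equation}
The group $G$ is transitive on $X^\omega$, and its simple quotients have order at most $d!$. Only primes up to $d$ divide its order. It is finitely generated, as the tower is unramified outside $\cP$. If $N$ is normal in $G$, then $N_v$ is normal and depends only on $n=|v|$; we denote it by $N_n$.

For $\beta\notin\cP$, a place of $\Kb(t_v:v\in X^*)$ above $t=\beta$ labels the preimages of $\beta$ as $\beta_v$. It identifies $G_\infty(f,\beta)$ with a decomposition group $H(\beta)\leq A$, and then $H(\beta)_v=H(\beta_v)$.

Finally, let $\cV_n(\Gamma)$ be the verbal subgroup of a profinite group $\Gamma$ defined by the laws of the symmetric group $S_n$. It lies in every subgroup of index at most $n$, and a surjection $\Gamma\to\Gamma'$ maps it onto $\cV_n(\Gamma')$. It is open if $\Gamma$ is finitely generated, because a finite group generates a locally finite variety.

Say that $f$ is \emph{mixing} if every open $U\leq G$ has $U_v=G$ for all sufficiently long $v$.

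\begin{proposition}\label{reduction}
There are an open normal subgroup $G^0\leq G$, a Galois cover $\theta:\PP\to\PP$ with group $G/G^0$, and a mixing non-special PCF map $\tilde f$ of degree $d$ over $\Kb$, such that $\theta\circ\tilde f=f\circ\theta$. The map $\theta$ sends the post-critical set of $\tilde f$ into $\cP$. It identifies the generic preimage trees, and the geometric monodromy group of $\tilde f$ with $G^0$.
\end{proposition}
\begin{proof}
For $U$ open and normal, and $x\in X$,
\begin{equation}\label{index}
[G:U_1]\leq[\St_G(x):\St_U(x)]\leq[G:U].
\end{equation}
Call $U$ \emph{stable} if $U_1=U$; by \eqref{index} it is enough that $U_1\subseteq U$. So finite intersections of stable subgroups are stable. There are finitely many subgroups of each index, so the sequence $(U_n)$ is eventually periodic. The intersection over a period is stable. Thus the deep sections of any open subgroup contain a stable subgroup.

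Let $V$ be stable, with fixed field $L$, and let $\theta:Y\to\PP$ be the corresponding cover. Equality in \eqref{index} says that $L(t_x)=\iota_xL$ and that this field has degree $d$ over $L$. The inclusion $L\subset\iota_xL\cong L$ gives $\tilde f:Y\to Y$ of degree $d$ with $\theta\circ\tilde f=f\circ\theta$. Hence $Y$ has genus at most $1$. Since $f$ is not special, $Y=\PP$ and $\tilde f$ is not special.

Suppose $[G:V]>\max(60,4d)$. Then $G/V$ is cyclic or dihedral. Two points of $Y$ have $e_\theta>2d$, and all others have $e_\theta\leq2$. By $e_\theta(y)e_f(\theta y)=e_{\tilde f}(y)e_\theta(\tilde fy)$ these two points form a backward invariant set. So $\tilde f$ is a power map, a contradiction. There is therefore a smallest stable subgroup $G^0$, and we take $V=G^0$.

As $\theta$ is branched only over $\cP$, it maps the post-critical set of $\tilde f$ into $\cP$. Write $L=\Kb(s)$, and choose the $\iota_x$ so that they send $s$ to the roots of $\tilde f(z)=s$; this changes section groups only by $G$-conjugation. Then $\Kb(s_v)=\Kb(s,t_v)$ for all $v$. Hence the monodromy group of $\tilde f$ is $G^0$, and $\tilde f$ is mixing by the first paragraph.
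\end{proof}

\begin{proposition}\label{primitive}
For $\xi\in X^\omega$, the stabilizer $S=\St_G(\xi)$ is non-trivial, and every subgroup $L$ with $S\subsetneq L\subseteq G$ is open.
\end{proposition}
\begin{proof}
For each $a\in\cP$ fix a place above $t=a$, with procyclic inertia group $I_a$. Reduction attaches to $\xi'\in X^\omega$ a backward orbit $a=a_0,a_1,\dots$, and
$$e_a(\xi'):=\#I_a\xi'=\prod_{n\geq1}e_f(a_n).$$
Let $O_a$ be the set of $\xi'$ for which all the $a_n$ lie in $\cP$. Off $O_a$ the function $e_a$ is finite and locally constant. If $a$ is periodic, then $O_a$ is the single $I_a$-orbit attached to its cycle.

There is a periodic non-exceptional $a\in\cP$ with $e_a$ non-constant off $O_a$. Otherwise, for each non-exceptional $z$, the product $\prod_{n\geq1}e_f(z_n)$ would have one value $r(z)$ on all backward orbits of $z$ that leave $\cP$, and $f$ would be special. Fix such an $a$. Some element of $I_a$ fixes one point and moves another, so $S\neq1$. A backward orbit may run round the cycle any number of times before leaving it. Hence $e_a$ is non-constant on $W\setminus O_a$ for every open $W$ meeting $O_a$.

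Suppose that $L\supsetneq S$ is not open. An open $M\supseteq S$ contains some $\St_G(\xi_m)$, so its fixed field is rational by L\"uroth's theorem. Riemann--Hurwitz gives
$$\sum_{b\in\cP}\int_G\Bigl(1-\frac1{\#(I_bgM/M)}\Bigr)\dd g=2-\frac2{[G:M]}.$$
Let $M$ decrease to $L$, and then to $S$. Both limits are $2$, so $e_a(g\xi)=\#(I_agL/L)$ for almost all $g$. For $l\in L$ we get $e_a(gl\xi)=e_a(g\xi)$ for almost all $g$. By the local behaviour of $e_a$ just described, $O_a$ and the level sets of $e_a$ are unions of sets $gL\xi$. After conjugating we may assume $\xi\in O_a$. Then $L\xi\subseteq O_a=I_a\xi$, so $I_a\cap L$ moves $\xi$.

If the cycle of $a$ has no critical point, then $O_a=\{\xi\}$, a contradiction. Otherwise pass to an iterate and a coordinate in which $a=\infty$ is fixed, of local degree $e$ with $2\leq e<d$. The group $I_a$ acts on $O_a$ through the torsion-free group $\varprojlim\mathbb Z/e^m$. So the orbit $(I_a\cap L)\xi$ is infinite.

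If a backward orbit stays at $\infty$ for exactly $j$ steps, then $e^j\leq e_a\leq e^jd^{\#\cP+1}$, and $e_a$ is determined by the first $j+\#\cP+1$ steps. Hence $\{e_a\geq e^{m-\#\cP-1}\}$ is a union of cylinders of level $m$, as well as of sets $gL\xi$. It therefore contains $M\xi$, where $M=\langle L,\St_G(\xi_m)\rangle$. Write the fixed field of $M$ as $\Kb(B_m(t_{\xi_m}))$ with $B_m(\infty)=\infty$, so that $f^m=A_m\circ B_m$. The poles of $B_m$ are the points $a_m$ attached to $M\xi$. They lie in $f^{-c}(\infty)$ for some $c$ independent of $m$. The local degree $r_m=\#(I_a\cap M)\xi_m$ of $B_m$ at $\infty$ tends to infinity.

Work over $\mathbb C$, with a local coordinate $w$ at $\infty$ such that $w\circ f=w^e$. Then $B_m\in\mathbb C((w^{r_m}))$. Let $Q_m$ and $R_m$ be the denominators of $f^m$ and $A_m$. Let $\rho_m=\sum_{b\neq\infty}\mu_{m,b}\,\dd z/(z-b)$, where $\mu_{m,b}\deg B_m$ is the order of the pole of $B_m$ at $b$. Comparing divisors gives
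$$d^{-m}\dlog Q_m=\sum_{j<m}d^{-j-1}(f^j)^*\dlog Q_1=\rho_m+d^{-m}\dlog(R_m\circ B_m).$$
The left side converges coefficientwise to a form $\omega$ with residue $-1$ at $\infty$ and $d\cdot\omega=\dlog Q_1+f^*\omega$. Along a subsequence, $\rho_m$ tends to $\rho=\sum\mu_b\,\dd z/(z-b)$ with $\mu_b\geq0$. As $r_m\to\infty$, we get $\omega-\rho=\kappa\,\dd w/w$ for a constant $\kappa$. Thus
$$(d-e)\kappa\,\dd w/w=\dlog Q_1+f^*\rho-d\cdot\rho.$$
If $\kappa\neq0$, then $\dd w/w$ is a rational differential that $f^*$ multiplies by $e$. Its poles form a finite backward invariant set, so $\infty$ is exceptional, which is false. If $\kappa=0$, taking residues shows that $D=\sum_{b\neq\infty}\mu_b[b]$ has degree $1$ and that $f^*D=dD$. Its support is then a non-empty forward invariant subset of $f^{-c}(\infty)$ avoiding $\infty$, which is absurd.
\end{proof}

For the rest of this section we assume that $f$ is mixing.

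\begin{proposition}\label{normal}
Let $N\neq1$ be normal in $G$. Then $N_n=G$ for large $n$, and $G/N$ is virtually nilpotent.
\end{proposition}
\begin{proof}
By Proposition \ref{primitive}, $N\St_G(\xi)$ is open. So $N$ has open orbits, and $N_n$ is transitive for $n$ large. For the first claim we may thus assume that $N$ is transitive. Then $G/N=\St_G(x)/\St_N(x)$, and the section map gives a surjection $G/N\to G/N_1$. If $M\supseteq N_1$ is a maximal open normal subgroup, its preimage $M'\supseteq N$ is one too, and $M'_1=M$. Iterating, every maximal open normal subgroup containing $N_n$ is $M'_n$ for some maximal open normal $M'$. There are finitely many such $M'$, as their indices are at most $d!$. By mixing they all have $M'_n=G$ for large $n$. Hence $N_n=G$.

Fix such an $n$. For $v\in X^n$ let $Z^v$ be the kernel of $g\mapsto g|_v$ on $G[n]$. The image of $N[n]$ under this map is open, so $U=\bigcap_vZ^vN[n]$ is open. The iterated commutator of all the $Z^v$ lies in $\bigcap_vZ^v=1$. So $U$ is nilpotent modulo $N$.
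\end{proof}

The group $G$ is non-abelian, being transitive with non-trivial stabilizers. By Proposition \ref{normal}, the commutator of two non-trivial normal subgroups is therefore non-trivial.

\begin{proposition}\label{branch}
There is a subgroup $1\neq\Psi\leq G$, normal in $A$, with $v*\Psi\subseteq\Psi$ for all $v$.
\end{proposition}
\begin{proof}
\emph{Step 1: if $U$ is open, then $\St_U(\xi)$ moves every $\xi'\neq\xi$.} We may take $U$ normal. If $\St_U(\xi)$ fixes $g\xi\neq\xi$, it is contained in its conjugate by $g$, hence equal to it. By Proposition \ref{primitive} its normalizer is open, so it fixes a neighbourhood of $\xi$ pointwise. But $U_{\xi_n}=G$ for large $n$, so its section at $\xi_n$ is a point stabilizer of $G$, which is non-trivial.

\emph{Step 2.} Let $\mathcal Z$ be the set of subgroups of $G$ that move $\xi$ and have open normalizer. If $Z\in\mathcal Z$, then $Z\xi$ is infinite by Step 1. So the groups $Z_{\xi_n}$ are non-trivial. They are eventually normal by mixing, and eventually equal to $G$ by Proposition \ref{normal}. If an open $U$ normalizes $Z,Z'\in\mathcal Z$, then $Z\cap U$ and $Z'\cap U$ lie in $\mathcal Z$. Their commutator lies in $Z\cap Z'$, and its deep sections along $\xi$ contain $[G,G]$, which has no fixed point. Thus $\mathcal Z$ is closed under finite intersections.

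\emph{Step 3.} Let $x=\xi_1$ and $\xi'\notin xX^\omega$. Choose $g\in\St_G(\xi')$ moving some $\xi_j$. By mixing there are $n$ and $g'\in G[j]$ fixing $\xi'_n$ and having the same section there as $g$. Then $gg'^{-1}$ is trivial below $\xi'_n$ and moves $\xi$. So the pointwise stabilizer of $\xi'_nX^\omega$ lies in $\mathcal Z$. By compactness and Step 2, the group $\Rist(x)$ of elements of $G$ supported below $x$ is non-trivial. Its section at $x$ is normal in $G$. Hence there is $m$ such that $\Rist(x)_v=G$ whenever $v$ begins with $x$ and $|v|\geq m$.

\emph{Step 4.} For $N$ normal in $G$ and $|v|=n$, put $r_n(N)=\{g\in G:v*g\in N\}$. This is a normal subgroup independent of $v$, and $r_n\circ r_k=r_{n+k}$. We claim that
$$r_{n+1}(G)\supseteq[r_n(G),G]\quad(n\geq m),\qquad r_m([[N,G],G])\supseteq[r_m(N),G].$$
Let $g'\in G$. For the first inclusion take $g\in r_n(G)$ and $|v|=n$. Choose $h\in\St_G(x)$ with $h|_x=v*g$, and $y\in\Rist(x)$ fixing $xv$ with section $g'$. Then $[h,y]=xv*[g,g']$. For the second take $g\in r_m(N)$ and $v\in X^m$ beginning with $x$. Choose $h\in G$ moving $x$, and $y\in\Rist(x)$ fixing $v$ with section $g'$. Then $[[v*g,h],y]=v*[g,g']$.

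Write $N^{(j)}=[N,G,\dots,G]$, with $j$ copies of $G$. The group $N=r_m(G)^{(2m)}$ is non-trivial, and the claim gives $r_m(N)\supseteq r_{2m}(G)^{(m)}\supseteq N$. So $N$ lies in the decreasing intersection $\Psi:=\bigcap_nr_n(G)$. By construction $v*\Psi\subseteq\Psi$, and $\Psi$ is normal in $A$ because $A_v=A$.
\end{proof}

Put $\Psi(k):=\prod_{|v|=k}v*[\Psi,\Psi]$, a non-trivial normal subgroup of $G$. If $s$ moves $v$, then $[[v*g,s],v*g']=v*[g,g']$. Hence
\begin{equation}\label{double}
N\text{ normal in }G,\quad N\not\subseteq G[k]\quad\Longrightarrow\quad N\supseteq\Psi(k).
\end{equation}
Next we show that the constant field of the tower is too small to absorb $G$.

\begin{proposition}\label{constants}
There is $k_0$ such that $G/G[k_0]$ is not a subquotient of $A/G$.
\end{proposition}
\begin{proof}
Let $\Psi^X=\prod_xx*\Psi$, and let $Z$ be the centralizer of $G/\Psi^X$ in $A[1]$. By Proposition \ref{normal}, $G/\Psi^X$ is finitely generated and virtually nilpotent. It embeds in a finite product of characteristic quotients, each virtually pro-$q$ of finite rank for a prime $q\leq d$. The automorphism group of such a quotient has finite rank \cite[Theorem 5.7]{DDMS}. So $A/Z$ has finite rank.

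For $a\in Z$, both $a$ and $a|_x$ centralize $G/\Psi$. By \eqref{selfsim}, $a^{-1}a|_x$ lies in $G$, so modulo $\Psi$ it commutes with $G$ and with $Z$. Hence a commutator $c$ of two elements of $Z$ has $c|_x\in c\Psi$ for all $x$. The homomorphism $\delta(g)=\prod_xx*g$ thus satisfies $\delta(c)\in c\Psi$ and $\delta(\Psi)\subseteq\Psi$. So $\delta^n(c)\in c\Psi$ for all $n$. Since $\delta^n(c)\to1$, we get $c\in\Psi$.

It follows that, for some $r$, every subquotient of $A/G$ has an abelian normal subgroup with quotient of rank at most $r$. Choose $j$ with $\Psi/\Psi[j]$ non-abelian. Then $G/G[n+j]$ contains $(\Psi/\Psi[j])^{d^n}$. Any quotient of this power by an abelian normal subgroup maps onto a product of $d^n$ non-trivial groups. Such a product has rank at least $d^{n-1}$, which exceeds $r$ for large $n$.
\end{proof}

Call $H\leq A$ \emph{$k$-full} if $HA[k]\supseteq G$, and \emph{full} if $H\supseteq G$. If $H$ is $k$-full and $|v|\leq k$, then $H_v$ is $(k-|v|)$-full.

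\begin{proposition}\label{criterion}
There are $k_1$ and $n_1$ with the following property. If $H\leq A$ and $H_v$ is $k_1$-full for every word $v$, then $H_v$ is full whenever $|v|\geq n_1$.
\end{proposition}
\begin{proof}
We first show that, for $k_2$ large enough,
\begin{equation}\label{onestep}
M\leq G\text{ is $k_2$-full and }M_x=G\text{ for all }x\in X\quad\Longrightarrow\quad M=G.
\end{equation}
Let $p_x:G[1]\to G$ be the section map and $\Gamma_x$ its image, an open subgroup. We have $M[1]G[k_2]=G[1]$. Also $p_x(M[1])$ has index at most $d!$ in $G$, so it contains the open subgroup $\cV_{d!}(G)$. For $k_2$ large it follows that $p_x(M[1])=\Gamma_x$.

Choose $j$ such that the $(d-1)$-th term of the lower central series $\Psi\supseteq[\Psi,\Psi]\supseteq\cdots$ is not in $G[j]$. Choose $n$, and then $k_2$, so that $G[k_2-1]\subseteq\cV_n(\Gamma_x)\subseteq G[j]$ for all $x$. Let $g\in\Psi$ and $y\neq x$. Take $s\in M[1]$ congruent to $x*g$ modulo $G[k_2]$. Then $p_y(s)\in\cV_n(\Gamma_y)=p_y(\cV_n(M[1]))$. After correcting $s$ by an element of $\cV_n(M[1])$, we have $p_y(s)=1$ and $p_x(s)\in gG[j]$.

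Take iterated commutators of such elements, one for each $y\neq x$. This shows $(M\cap\Rist(x))_x\not\subseteq G[j]$. That group is normal in $M_x=G$, so it contains $\Psi(j)$ by \eqref{double}. Hence $M\supseteq\Psi(j+1)$. The group $G/\Psi(j+1)$ is finitely generated, virtually nilpotent and involves finitely many primes, so its Frattini subgroup is open. Enlarging $k_2$ gives \eqref{onestep}.

Now take $n_1\geq k_0$ with $\Psi(k_0)_{n_1}=G$, and put $k_1=k_2+n_1$. If $H$ is $k_1$-full, then $N=(H\cap G)G[k_1]$ is normal in $G$. It is not contained in $G[k_0]$, since otherwise $G/G[k_0]$ would be a subquotient of $H/(H\cap G)\leq A/G$. By \eqref{double}, $N_{n_1}=G$. So $(H\cap G)_w$ is $k_2$-full for $|w|=n_1$.

Apply this to every $H_v$. We find that for $|w|\geq n_1$ all sections of $H'=(H\cap G)_w$ are $k_2$-full. Let $M$ be an open subgroup of $G$ containing $H'$. By mixing, $M_v=G$ for long $v$. Descending induction on $|v|$, using \eqref{onestep}, gives $M=G$. Hence $H'=G$.
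\end{proof}

\begin{proposition}\label{conjugates}
Given $k$ and $\eta>0$, there is $b\geq1$ with the following property. Let $H\leq G$ and $s\in G\setminus G[k]$. If $\Sigma=\{g\in G:gsg^{-1}\in H\}$ has Haar measure at least $\eta$, then $H_v=G$ for some $v\in X^b$.
\end{proposition}
\begin{proof}
Let $s$ move $w\in X^k$. Some coset $g(w*\Psi)$ meets $\Sigma$ in relative measure at least $\eta$, and we may take $g\in\Sigma$. After conjugating $H$ we may assume $g=1$. For $r\in\Sigma\cap(w*\Psi)$, the element $rsr^{-1}s^{-1}\in H$ fixes $w$ and has section $r|_w$. So $H_w\cap\Psi$ has index at most $n=\lceil1/\eta\rceil$ in $\Psi$, and contains $\cV_n(\Psi)$. This normal subgroup of $G$ is non-trivial: otherwise $G$, which is a section of $\Psi$, would have $\cV_n(G)=1$ and be finite. Proposition \ref{normal} concludes.
\end{proof}

\section{Proof of Theorem \ref{full}: wild ramification}\label{local}
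In this section $f$ is any PCF map. Let $\hat h$ be its canonical height. At a place $\mathfrak v$ of $K$, let $\mu_{\mathfrak v}$ be the canonical measure on the Berkovich line. Its support is the Julia set, and classical points have measure zero. Finite Galois-stable sets whose cardinality tends to infinity and whose canonical height tends to zero equidistribute to $\mu_{\mathfrak v}$ \cite{FRL}. Put
$$[z,w]=\frac{|z-w|}{\max(1,|z|)\max(1,|w|)},\qquad f^\#(z)=|f'(z)|\frac{\max(1,|z|)^2}{\max(1,|f(z)|)^2}.$$
The Arakelov--Green function is $g_{\mathfrak v}(z,w)=-\log[z,w]+u(z)+u(w)$, with $u$ continuous and bounded. It is bounded below and satisfies \cite[Chapter 10]{BR}
$$\int g_{\mathfrak v}(\cdot,w)\,\dd\mu_{\mathfrak v}=0,\qquad\sum_{f(z')=z}g_{\mathfrak v}(z',w)=g_{\mathfrak v}(z,f(w)),\qquad\sum_{\mathfrak v}n_{\mathfrak v}g_{\mathfrak v}(z,w)=\hat h(z)+\hat h(w).$$
In the last formula $z\neq w$ are $K$-rational and $n_{\mathfrak v}>0$ are the usual weights. Factoring the Jacobian of a homogeneous lift of $f$ gives the identity \cite{Okuyama}
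\begin{equation}\label{jacobian}
-\log f^\#(z)=-\chi_{\mathfrak v}+\sum_cg_{\mathfrak v}(z,c)+2u(z)-2u(f(z)).
\end{equation}
Here $c$ runs over the critical points with multiplicity, and $\chi_{\mathfrak v}=\int\log f^\#\,\dd\mu_{\mathfrak v}$ is the Lyapunov exponent.

\begin{proposition}\label{place}
There is a finite place $\mathfrak p$ with $\chi_{\mathfrak p}<0$. The Julia set at $\mathfrak p$ contains a point of type II.
\end{proposition}
\begin{proof}
We may assume that the critical points, and some cycle avoiding them, are $K$-rational. All these points have canonical height zero. Summing \eqref{jacobian} over the cycle and over all places gives $\sum n_{\mathfrak v}\chi_{\mathfrak v}=0$. At archimedean places $\chi_{\mathfrak v}\geq\frac12\log d$ \cite{BD}. This proves the first claim.

The functions $g_{\mathfrak p}(\cdot,c)$ are lower semicontinuous with integral zero. By \eqref{jacobian} and equidistribution, all but finitely many cycles have a Galois conjugate on which $-\log f^\#$ has positive mean. So there are infinitely many attracting cycles at $\mathfrak p$. By Rivera-Letelier \cite{RL} (see also \cite[Chapter 9]{Ben}), the components of their immediate basins are rational open discs, with at most $d-1$ cycles excepted. The boundary of such a disc is a Julia point of type II.
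\end{proof}

After enlarging $K$ and changing coordinate, we assume that the Gauss point lies in the Julia set at $\mathfrak p$. Fix $\Kb\subset\Kp$. Let $p$ be the residue characteristic and $\nu$ the valuation with $\nu(p)=1$. From now on $|\cdot|=p^{-\nu}$, logarithms of absolute values are to base $p$, and $\lambda:=-\log f^\#$. The function $\lambda$ is bounded below.

Let $E$ be the maximal unramified extension of $K_{\mathfrak p}$, let $O$ be the valuation ring of $\Kp$, and put $\Omega=\Omega_{O/O_E}$. Write $\ell(\omega)$ for the valuation of the annihilator of $\omega\in\Omega$, so that $\ell(a\omega)=\max(0,\ell(\omega)-\nu(a))$. By Fontaine \cite{Fontaine}, $\Omega\cong\Kp/O$. Moreover $\ell(\dd\pi)$ is the valuation of the different of $L/E$ if $\pi$ is a uniformizer of a finite extension $L$, and $\ell(\dd\zeta)=n+O(1)$ if $\zeta$ is a root of unity of order $p^n$.

For $\beta\in\PP(\Kp)$ put $\ell(\beta)=\ell(\dd y)$, where $y\in\{\beta,1/\beta\}$ is integral. Let $\delta(\beta)$ be the valuation of the different of $E(\beta)/E$, and put
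$$\Delta(\beta):=\delta(\beta)-\ell(\beta)\geq0.$$
Recall that the different of an extension of degree $n$ has valuation at most $1+\log_pn$ \cite[III, \S6]{Serre}.

\begin{proposition}\label{reset}
There are constants $c_0$ and $c(\epsilon)$, for $\epsilon>0$, such that the following hold whenever $\beta$ is not critical and $\gamma=f(\beta)$.

$(1)$ If $\ell(\gamma)>c_0$, then $\ell(\beta)=\ell(\gamma)+\lambda(\beta)$.

$(2)$ If $\delta(\beta)-\delta(\gamma)\geq\epsilon$, then $\Delta(\beta)\leq\lambda(\beta)+c(\epsilon)$.
\end{proposition}
\begin{proof}
Let $y=\beta^{\pm1}$ and $z=\gamma^{\pm1}$ be integral. Then $z=P(y)/Q(y)$ for one of four fixed coprime pairs $P,Q\in O_E[Y]$, and resultants give a bound $\nu(Q(y))\leq c_0$. Put $R=P-zQ$. We have $\nu(R'(y))=\nu(Q(y))+\lambda(\beta)$ and $Q(y)\dd z=R'(y)\dd y$. This proves $(1)$.

For $(2)$, let $\pi$ be a uniformizer of $E(\beta)$. If $\nu(\pi)>\epsilon/2d$, then $[E(\beta):E]$ is bounded, and hence so is $\Delta(\beta)$. Suppose not. Some embedding $\sigma\neq1$ over $E(\gamma)$ has $\nu(\sigma\pi-\pi)\geq\epsilon/d$, so $q=\sigma\pi/\pi$ has $\nu(q-1)\geq\epsilon/2d$. From $\nu\binom ij\geq\nu(i)-\nu(j)$ we get $\nu(q^i-1)\geq\nu(i)-c'(\epsilon)$ for all $i\geq1$.

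Write $y=B(\pi)$, where $B=\sum b_iY^i\in O_E[Y]$ has degree less than $[E(\beta):E]$. The non-zero terms of $B'(\pi)$ have distinct valuations. Hence
$$\nu(\sigma y-y)=\nu\Bigl(\sum b_i\pi^i(q^i-1)\Bigr)\geq\nu(B'(\pi))-c'(\epsilon)\geq\Delta(\beta)-c'(\epsilon).$$
On the other hand, $y$ and $\sigma y$ are distinct integral roots of $R$. So $\nu(\sigma y-y)\leq\nu(R'(y))\leq c_0+\lambda(\beta)$.
\end{proof}

\begin{proposition}\label{drift}
There are a bounded function $\psi\leq\lambda$ and constants $\epsilon,C_0>0$ such that, for all $\beta\in\PP(\Kp)$ and all $n$,
$$d^{-n}\sum_{f^n(z)=\beta}\ \sum_{i<n}\psi(f^i(z))\geq3\epsilon n-C_0.$$
\end{proposition}
\begin{proof}
For an integer $T$ put $g^T(z,c)=\min(T,-\log[z,c])+u(z)+u(c)$. Define $\psi$ by the right side of \eqref{jacobian}, with $g^T$ in place of $g_{\mathfrak p}$. The residue field is infinite, so given $\beta$ and $j$ there is $c'$ with $[c,c']\leq p^{-T}$ and $[z,c']=\max([z,c],p^{-T})$ for all $z\in f^{-j}(\beta)$. The mean of $g^T(\cdot,c)$ on $f^{-j}(\beta)$ is then
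$$d^{-j}g_{\mathfrak p}(\beta,f^j(c'))+u(c)-u(c')\geq-O(d^{-j})-o(1),$$
where $o(1)\to0$ as $T\to\infty$, uniformly in $\beta$ and $j$. Sum over $c$ and $1\leq j\leq n$. The terms $2u-2u\circ f$ telescope and $\chi_{\mathfrak p}<0$, so any large $T$ works.
\end{proof}

For an algebraic function $\varphi$ of $t$ put $\varphi^\#=|\dd\varphi/\dd t|\max(1,|t|)^2/\max(1,|\varphi|)^2$. This is a continuous function, with values in $[0,\infty]$, on the Berkovich curve on which $\varphi$ is defined. We have $t_w^\#=1/(f^n)^\#(t_w)$ for $|w|=n$. So Proposition \ref{drift} gives
\begin{equation}\label{expansion}
\max_{|w|=n}t_w^\#\geq p^{3\epsilon n-C_0}
\end{equation}
at all $\Kp$-points, and by density at all points.

Proposition \ref{reset}(1) says nothing until $\ell$ has become large. The next statement provides this first step, uniformly in the degree of the point. Its proof is the classical argument that the Faltings extension does not split (compare \cite{Faltings}).

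\begin{proposition}\label{start}
For every $C$ there are an integer $r$ and an open neighbourhood $\mathcal U$ of the Gauss point with the following property. For each $\beta\in\mathcal U\cap\PP(\Kp)$ there are $j\leq r$ and $\beta'\in f^{-j}(\beta)$ with $\ell(\beta')\geq C$.
\end{proposition}
\begin{proof}
Extend the Gauss valuation to an algebraic closure $\overline F$ of $\Kp(t)$, with valuation ring $\cO$. Let $F$ be the henselization of $\Kp(t)$, and let $\Gamma=\operatorname{Gal}(\overline F/F)$. By semistable reduction, $\cO$ is a filtered union of localizations of smooth $O$-algebras. Hence there is a $\Gamma$-equivariant exact sequence
$$0\to\mathcal T\to\Omega_{\cO/O_E}\to\overline F\,\dd t,\qquad\mathcal T=\Omega\otimes_O\cO\cong\overline F/\cO.$$
For each word $w$ choose $y_w\in\{t_w,1/t_w\}\cap\cO$. Let $\mathcal M$ be the $\cO$-span of the $\dd y_w$. It is $\Gamma$-stable, and by \eqref{expansion} it maps onto $\overline F\,\dd t$.

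We claim that $\mathcal M\supseteq\mathcal T$. If not, a fixed power of $p$ kills $\mathcal M\cap\mathcal T$. Let $\tau^{p^n}=t$, let $\zeta$ have order $p^n$, and write $\sigma\tau=\zeta^{k(\sigma)}\tau$ for $\sigma\in\Gamma$. Choose $\vartheta\in\mathcal T$ with $\dd\tau/\tau-\vartheta\in\mathcal M$. Then
$$k(\sigma)\,\dd\zeta/\zeta-(\sigma\vartheta-\vartheta)\in\mathcal M\cap\mathcal T.$$
In $\overline F/\cO$, represent $\dd\zeta/\zeta$ by $a\in\Kp$, with $\nu(a)=-n+O(1)$, and represent $\vartheta$ by $ah$. Then $\nu(\sigma h-h-k(\sigma))\geq n-O(1)$ for all $\sigma$. Ax's lemma \cite{Ax} says that an element moved only by valuation at least $V$ by the Galois group of a henselian field is within valuation $V-p/(p-1)^2$ of that field. Applying it to $F(\tau)$, we may assume $h=\sum_{0\leq i<p^n}a_i\tau^i$ with $a_i\in F$. The $\tau^i$ are orthonormal over $F$. So there is $\sigma$ with $k(\sigma)=1$, and for it
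$$\nu(\sigma h-h-1)=\nu\Bigl(-1+\sum_{i>0}a_i(\zeta^i-1)\tau^i\Bigr)\leq0.$$
For large $n$ this is a contradiction, and the claim follows.

Pick $\gamma\in O$ with $\ell(\gamma)\geq|C|+6$. By the claim there is a finite relation $\dd\gamma=\sum a_w\dd y_w$. It remains to specialize it. It holds in $\Omega_{R/O_E}$ for a subalgebra $R=O_E[\varphi_1,\dots,\varphi_m]$ of $\cO$ whose generators include $\gamma$ and the $a_w,y_w$ that occur. In other words, its coefficient vector is $\sum_jc_j(\varphi)\nabla\Phi_j(\varphi)$, where $c_j,\Phi_j$ are polynomials over $O_E$ and $\Phi_j(\varphi)=0$. Let $D\geq1$ bound their degrees. Let $\varpi$ be a root, of order prime to $p$, of a uniformizer of $E$, with $\nu(\varpi)\leq1/2D$. Then $p\,\dd\varpi=0$.

Let $Y$ be a curve on which $t$ and the $\varphi_i$ are defined. The conditions $|\varpi\varphi_i|<1$ define an open subset of $Y^{\rm an}$ containing a point above the Gauss point. Its image $\mathcal U$ under $t$ is open. At a $\Kp$-point of this subset, $\varpi^D\Phi_j(\varphi)=0$ is a polynomial relation over $O_E$ between $\varpi$ and the integers $\varpi\varphi_i$. Differentiate it, multiply by $p^2\varpi^{1-D}c_j(\varphi)\in pO$, and sum over $j$. This gives
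$$p^2\,\dd(\varpi\gamma)=\sum(p^2a_w)\,\dd(\varpi y_w)\quad\text{in }\Omega.$$
The Leibniz rule gives $\ell(\dd(\varpi\gamma))\geq\ell(\gamma)-2$ and $\ell(\dd(\varpi y_w))\leq\ell(y_w)+2$; if the value of $y_w$ is not integral, differentiate $(\varpi y_w)y_w^{-1}=\varpi$. So one of the finitely many $t_w$ involved takes a value with $\ell\geq C$.
\end{proof}

Propositions \ref{reset} and \ref{drift} give a constant $c_1$ such that, if $f(\beta)=\gamma\notin\cP$ and $\ell(\gamma)>c_0$, then
\begin{equation}\label{step}
\ell(\beta)\geq\ell(\gamma)+\psi(\beta),\qquad\Delta(\beta)\leq\max\bigl(c_1,\ \Delta(\gamma)+\epsilon-\psi(\beta)\bigr).
\end{equation}
Indeed, $\Delta(\beta)-\Delta(\gamma)=\delta(\beta)-\delta(\gamma)-\lambda(\beta)$. This is at most $\epsilon-\psi(\beta)$ if $\delta(\beta)-\delta(\gamma)<\epsilon$, and also if $\lambda(\beta)\geq\sup\psi+1+\log_pd$. In the remaining case, Proposition \ref{reset}(2) bounds $\Delta(\beta)$.

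\begin{proposition}\label{walk}
There is $C_1$ with the following property. If $\beta\notin\cP$ and $\ell(\beta)\geq C_1$, then for each $n$ at least half of the points $\beta'\in f^{-n}(\beta)$ satisfy
$$\ell(\beta')\geq\ell(\beta)+\epsilon n-C_1,\qquad\Delta(\beta')\leq C_1+\max(0,\Delta(\beta)-\epsilon n).$$
\end{proposition}
\begin{proof}
Let $\beta_0=\beta$ and let $\beta_i$ be a uniformly random preimage of $\beta_{i-1}$. Fix $m$ large. By Proposition \ref{drift}, the sum of $\psi(\beta_i)$ over $m$ consecutive indices has expectation at least $\frac52\epsilon m$, conditionally on the past. Since $\psi$ is bounded, Azuma's inequality shows that the sum over any given $J$ consecutive indices is less than $2\epsilon J$ with probability $O(e^{-cJ})$, uniformly.

So there is $C'$ such that, with probability at least $\frac12$, every initial or final segment of $\{1,\dots,n\}$ has sum at least $2\epsilon J-C'$, where $J$ is its length. Take $C_1>c_0+c_1+C'$. On this event the initial segments show inductively that \eqref{step} applies at each step, and they give the bound for $\ell$. The final segments give the bound for $\Delta$.
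\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{full}}
Until further notice $f$ is PCF, non-special, mixing, and normalized as in Section \ref{local}. A point $\gamma\in\PP(\Kb)\setminus\cP$ is called $k$-full, or full, if $H(\gamma)$ is. Both properties are invariant under $\operatorname{Gal}(\Kb/K)$. We call $\gamma$ \emph{$(C,\eta,T)$-good} if $\hat h(\gamma)\leq1/T$ and a proportion at least $\eta$ of its conjugates over $K$ satisfy $\Delta\leq C$ and $\ell\geq T$.

\begin{proposition}\label{hit}
Given $C,\eta>0$, there is $b\geq1$ with the following property. For every $k$ there is $T$ such that, if $\gamma$ is $(C,\eta,T)$-good, then $f^{-b}(\gamma)$ contains a $k$-full point.
\end{proposition}
\begin{proof}
Choose $k_*$ with $3\epsilon k_*-C_0>C+2$, and let $b$ be given by Proposition \ref{conjugates} for $k_*$ and $\eta$. Suppose the statement fails for some $k$, and let $\gamma_i$ be a $(C,\eta,i)$-good counterexample. The degrees of the $\gamma_i$ tend to infinity, because $\ell\leq\delta$.

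Put $n=k+b+k_*$ and $\cK=K(t_w:|w|=n)$. Let $Y$ be the smooth projective curve over $K$ with function field $\cK$; it need not be geometrically connected. Passing to a subsequence, we may assume that the image $\overline H$ of $H(\gamma_i)$ in $\operatorname{Gal}(\cK/K(t))=A/A[n]$ is constant. Let $y_i\in Y(\Kb)$ be the chosen point above $\gamma_i$. For every conjugate $y$ of $y_i$ and every $\varphi\in\cK^{\overline H}$, the value $\varphi(y)$ is rational over $K(t(y))$.

By Yuan's theorem \cite[Theorem 3.1]{Yuan}, applied on each geometric component to the pull-back of the canonical metric, the Galois orbits of the $y_i$ equidistribute on $Y^{\rm an}_{\mathbb C_p}$ to the normalized pull-back $\tilde\mu$ of $\mu_{\mathfrak p}$. This measure is invariant under $A/A[n]$ and gives no mass to $Y(\Kb)$. Restrict the orbit measures to those $y$ for which $t(y)$ has $\Delta\leq C$ and $\ell\geq i$. A subsequence converges to a measure $\mu'\leq\tilde\mu$ of mass at least $\eta$.

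Let $\varphi\in\cK^{\overline H}$ be non-constant, and let $y$ be one of the points retained. Choose $\tau=t^{\pm1}$ and $\phi=\varphi^{\pm1}$ integral at $y$. Let $\Phi(\tau,\phi)=0$ be their irreducible relation, with integral coefficients. Then $\Phi_\tau\dd\tau=-\Phi_\phi\dd\phi$ holds in $\Omega$ at $y$. If $\nu(\Phi_\tau(y))<i$, both sides are non-zero, and so
$$\log\varphi^\#(y)=\ell(\phi(y))-\ell(\tau(y))\leq\delta(t(y))-\ell(t(y))\leq C.$$
The four functions $\Phi_\tau$ are non-zero, and their zeros have $\tilde\mu$-measure zero. Hence $\varphi^\#\leq p^C$ holds $\mu'$-almost everywhere. Let $\Xi$ be the set of points outside $Y(\Kb)$ at which this inequality holds for every $\varphi\in\cK^{\overline H}$. As $\cK$ is countable, $\tilde\mu(\Xi)\geq\eta$.

A point $x\notin Y(\Kb)$ gives an absolute value on $\cK$. Let $\tau=t$ if $|t|_x\leq1$ and $\tau=1/t$ otherwise. Put $\partial=\dd/\dd\tau$, $\varrho=p^{-C-2}$ and
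$$\mathcal E_x=\Bigl\{\varphi\in\cK:\ \sup_j|\partial^j\varphi/j!|_x\,\varrho^j<\infty\Bigr\}.$$
This is a subring of $\cK$ containing its field of constants. Now let $x\in\Xi$. Scaling by powers of $p$ gives $|\partial\varphi|_x\leq p^{C+1}|\varphi|_x$ on the $\partial$-stable field $\cK^{\overline H}$. Hence $\mathcal E_x\supseteq\cK^{\overline H}$, and $\mathcal E_x$ is a field. For $0\neq\varphi\in\mathcal E_x$, the Taylor series of $\varphi$ is thus invertible on the open disc of radius $\varrho$. This forces $|\partial\varphi|_x\leq|\varphi|_x/\varrho$, so that $\varphi^\#(x)\leq p^{C+2}$. By \eqref{expansion}, some $t_w$ with $|w|=k_*$ is not in $\mathcal E_x$.

Thus, for $x\in\Xi$, the group $I_x=\operatorname{Gal}(\cK/\mathcal E_x)$ lies in $\overline H\cap(G/G[n])$ and acts non-trivially on $X^{k_*}$. If also $gx\in\Xi$, then $I_{gx}=gI_xg^{-1}$. By the invariance of $\tilde\mu$, some $x\in\Xi$ has $gx\in\Xi$ for a proportion at least $\eta$ of the $g\in G/G[n]$. So Proposition \ref{conjugates} applies to $G\cap H(\gamma_i)A[n]$. It gives $v\in X^b$ such that $H(\gamma_i)_v$ is $(n-b)$-full, contrary to the choice of $\gamma_i$.
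\end{proof}

Since $b$ does not depend on $k$, the conclusion can be fed back into the hypothesis.

\begin{proposition}\label{bootstrap}
Given $C,\eta>0$, there are $b$ and $T$ such that, if $\gamma_0$ is $(C,\eta,T)$-good, then $f^{-b}(\gamma_0)$ contains a full point.
\end{proposition}
\begin{proof}
Let $b_0$ be given by Proposition \ref{hit} for $(C,\eta)$. By \eqref{step} there is $C'$ such that, for all large $T$, every point of $f^{-b_0}(\gamma_0)$ is $(C',\eta,T-C')$-good. Let $b_1$ be given by Proposition \ref{hit} for $(C'+C_1,\eta/2)$. Put $k=k_1+b_1$, and take $T$ large in terms of all these constants. Then there is a $k$-full point $\gamma\in f^{-b_0}(\gamma_0)$.

We show by induction on $j$ that the points of $f^{-jb_1}(\gamma)$ are $k$-full and conjugate over $K(\gamma)$. This holds for $j=0$. Assume it for $j$. As $k\geq b_1$, the points of $f^{-(j+1)b_1}(\gamma)$ are conjugate over $K(\gamma)$. The $K$-conjugates of a point of $f^{-jb_1}(\gamma)$ are all the $jb_1$-th preimages of the conjugates of $\gamma$. By Proposition \ref{walk}, such a point is $(C'+C_1,\eta/2,T-C'-C_1)$-good. By Proposition \ref{hit}, one point of $f^{-(j+1)b_1}(\gamma)$ is $k$-full, and hence all are.

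So every iterated preimage of $\gamma$ is $k_1$-full. By Proposition \ref{criterion} the points of $f^{-n_1}(\gamma)$ are full. Take $b=b_0+n_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
We first keep the assumptions of this section, so that $G^0=G$. Let $\mathcal U$ and $r$ be given by Proposition \ref{start} for the constant $C_1$. As $\mathcal U$ meets the Julia set, $\eta_0:=\mu_{\mathfrak p}(\mathcal U)d^{-r}/4$ is positive. Let $b$ and $T$ be given by Proposition \ref{bootstrap} for $(C_1,\eta_0/2)$. None of these depends on $\alpha$.

Let $Z$ be the set of $K$-conjugates of $\alpha$. The set $f^{-n}(Z)$ is Galois-stable and has at least $d^n$ points, each of canonical height $d^{-n}\hat h(\alpha)$. By equidistribution there is $n_0=O(\log\|\alpha\|)$ such that a proportion at least $\mu_{\mathfrak p}(\mathcal U)/2$ of $f^{-n_0}(Z)$ lies in $\mathcal U$. Each such point has a preimage $\beta$, at depth at most $r$, with $\ell(\beta)\geq C_1$. Moreover
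$$\Delta(\beta)\leq\delta(\beta)\leq1+\log_p(d^{n_0+r}\#Z)=O(\log\|\alpha\|).$$
By Proposition \ref{walk} there is $C_2$ such that, for $n\geq C_2\log\|\alpha\|$, a proportion at least $\eta_0$ of $f^{-n}(Z)$ satisfies $\Delta\leq C_1$, $\ell\geq T$ and $\hat h\leq1/T$.

The $(C_1,\eta_0/2,T)$-good points therefore make up a proportion at least $\eta_0/2$ of $f^{-n}(Z)$. They form a Galois-stable set, so the same holds in $f^{-n}(\alpha)$. By Proposition \ref{bootstrap}, a proportion at least $\eta:=\eta_0d^{-b}/2$ of $f^{-n-b}(\alpha)$ is full. This is the first assertion.

Preimages of full points are full, so the proportion $q_n$ of non-full points in $f^{-n}(\alpha)$ decreases to a limit $q$. Applying the first assertion to each non-full point of level $n$ gives $q\leq(1-\eta)q_n$. Hence $q=0$.

For general $f$, take $G^0$, $\theta$ and $\tilde f$ from Proposition \ref{reduction}. Normalize $\tilde f$ as in Section \ref{local}, over a fixed finite extension of $K$. A point $\tilde\alpha\in\theta^{-1}(\alpha)$ is not post-critical for $\tilde f$, and $\|\tilde\alpha\|\ll\|\alpha\|$. The map $\theta$ identifies the trees of $\tilde\alpha$ and $\alpha$, and makes $G_\infty(\tilde f,\tilde\beta)$ a subgroup of $G_\infty(f,\theta(\tilde\beta))$. So the theorem for $\tilde f$ implies the theorem for $f$.
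\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each of the finitely many non-exceptional points of $\cP$ has an iterated preimage outside $\cP$. So Theorem \ref{full} gives, for every non-exceptional $\alpha$, a point $\beta\in f^{-n}(\alpha)$ with $G_\infty(f,\beta)\supseteq G^0$ and $d^n\leq\|\alpha\|^{C'}$, where $C'$ depends only on $f$ and $K$.

Let $\Psi\leq G^0$ be given by Proposition \ref{branch} for $\tilde f$, and fix $j$ such that $\Psi$ acts non-trivially on $X^j$. For $N\geq n+j$, the subgroups $v*\Psi$ with $|v|=N-n-j$ have disjoint supports and act non-trivially on $X^{N-n}$. Therefore
$$D_N(f,\alpha)\geq D_{N-n}(f,\beta)\geq2^{d^{N-n-j}}.$$
Since $\|\alpha\|\geq2$, we may choose $C$ with $\|\alpha\|^C\geq d^{n+j}$ for all $\alpha$. For $N<n+j$ the asserted bound then reads $D_N(f,\alpha)\geq1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
For non-special $f$, combine Theorem \ref{main} with the count of tree automorphisms. For special $f$, the lower bound is \eqref{baker}. In that case $f^{-N}(\alpha)$ lies in the image of boundedly many cosets of the $d^N$-torsion of $\mathbb G_m$ or of an elliptic curve, all defined over one number field. The Galois group acts on each coset by affine maps, so $\log D_N(f,\alpha)=O(N)$.
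\end{proof}

\end{document}
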